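\documentclass{amsart}
\usepackage{amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{exam}{Example}
\newtheorem{defn}{Definition}

\DeclareMathOperator{\ecken}{vert}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\cR}{\mathcal R}
\newcommand{\cB}{\mathcal B}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\Tu}{\operatorname{Tucker}}
\newcommand{\PPA}[1]{\mathrm{PPA}_{#1}}
\newcommand{\pto}{\rightsquigarrow}

\title[Borsuk-Ulam pairs and counting modulo $p$]{Borsuk-Ulam pairs, obstruction theory\\ and counting modulo $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every theorem on the non-existence of an equivariant map has a Tucker-type counterpart, and hence a search problem. We determine the complexity of this problem for all finite groups, all free domains and a wide class of simply connected targets, which includes the odd-dimensional spheres and the whole stable range. However deep the obstruction lies, there is a constructive proof by counting modulo a prime, and the search problem is complete for the intersection of the classes $\PPA p$ over the obstructed primes. Without simple connectivity the opposite holds: every total NP search problem reduces to a Tucker-lemma on the $2$-sphere.
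\end{abstract}
\maketitle

\section{Introduction}

A topological proof in combinatorics usually ends with the observation that some equivariant map $K\to Y$ does not exist. In discrete terms, every equivariant labelling of a fine subdivision of $K$ by vertices of $Y$ has a simplex whose labels do not fit together. For the Borsuk-Ulam-theorem this is Tucker's lemma, and Freund and Todd \cite{FT} find the simplex by following a path in a graph.

De Longueville and \v Zivaljevi\'c \cite{dLZ} asked for a proof of this kind for the group $\Z_p$. Beyond that, they hoped for a general recipe that turns topological proofs into constructive ones, and they expected it to be tied to obstruction theory. The question on $\Z_p$ has been answered, as we recall below. The general recipe is the subject of this article.

We show that it exists. Let a finite group $G$ act freely on $K$, and let $Y$ be simply connected. Assume a condition on the rational homotopy of $Y$ that holds for odd-dimensional spheres and in the stable range. If there is no $G$-map $K\to Y$, then the discrete statement can be proved by counting modulo $p$, for each prime $p$ at which an obstruction lives. Conversely, the discrete statement is exactly as strong as these counting principles: its search problem is complete for the intersection of the corresponding complexity classes (Theorem~\ref{thm:main}). It makes no difference whether the topological proof uses an Euler class, secondary operations or $K$-theory. For instance, Adams' theorem that every biskew map $\mathbb S^{15}\times\mathbb S^{15}\to\mathbb R^{16}$ has a zero yields a PPA-complete problem, and so has a path-following proof in the style of Freund and Todd.

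We also show that the recipe has a limit. Once $Y$ may have a fundamental group, every total NP search problem reduces to a Tucker-lemma for antipodal labellings of $\mathbb S^2$ (Theorem~\ref{thm:universal}).

\medskip
{\bf Outline of the paper.} Section~\ref{sec:review} recalls the classes $\PPA p$ and earlier work. In Section~\ref{sec:problems} we state the classification and split it into three theorems. Section~\ref{sec:ring} attaches a commutative ring to every search problem. Using this ring we pass from obstructions to counting arguments in Section~\ref{sec:member}, and back in Section~\ref{sec:hard}. Section~\ref{sec:local} supplies the local-global principle that joins the two directions. Applications follow in Section~\ref{sec:appl}, and targets with a fundamental group in Section~\ref{sec:universal}.

\section{Constructive proofs and counting modulo $p$}\label{sec:review}

The class TFNP consists of the search problems in which every instance has a solution of polynomial length and solutions can be checked in polynomial time. A problem \emph{reduces} to another one if there are polynomial-time maps that translate instances forward and solutions back. For a prime $p$, Papadimitriou's class $\PPA p$ \cite{Pap} consists of the problems in TFNP that reduce to the following one (see \cite[Theorem~1]{Hol} and \cite{GKSZ}).

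\begin{quote}
\emph{Partition modulo $p$.} Given $n$ in binary with $p\nmid n$, and a circuit computing a self-map of $\{0,\dots,n-1\}$, find an element that does not lie on a cycle of length $p$.
\end{quote}

The class $\PPA2$ is PPA. It can equally be defined by the task of finding a second vertex of degree one in a locally computable graph of degree at most two. So membership in $\PPA2$ makes precise the notion of a constructive proof in \cite{dLZ}, and $\PPA p$ is its analogue modulo $p$.

Tucker's lemma is $\PPA2$-complete, already in dimension two \cite{Pap,ABB}. Combinatorial proofs of Tucker-lemmas for cyclic groups and of the necklace theorem were given by Hanke, Sanyal, Schultz and Ziegler \cite{HSSZ} and by Meunier \cite{Meu}; see also \cite{CombDold} for Dold's theorem. The work closest to ours is that of Filos-Ratsikas, Hollender, Sotiraki and Zampetakis \cite{FHSZ}. They prove that several Tucker-lemmas for $\Z_p$ are $\PPA p$-complete, treat rotations of arbitrary order in the plane, and name Dold's theorem as a further goal. All these results concern particular spaces on which a primary obstruction is non-zero. We know of no earlier completeness result for a higher obstruction.

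\section{Tucker problems and obstructed primes}\label{sec:problems}

Throughout, $G$ is a finite group, $K$ and $Y$ are finite simplicial $G$-complexes, and $G$ acts freely on $K$. After one barycentric subdivision, the vertices of $K$ carry an invariant partial order that is linear on each simplex.

We use the edgewise subdivision $K_N$. On a simplex $v_0<\dots<v_r$ with barycentric coordinates $t_i$, put $x_i=N(t_i+\dots+t_r)$, so that $N\ge x_1\ge\dots\ge x_r\ge0$. The vertices of $K_N$ are the integer points. Its simplices are the chains $x^0\le\dots\le x^m$, in the coordinatewise order, with $x^m-x^0\in\{0,1\}^r$. This is compatible with faces and with the action.

\begin{defn}
An instance of $\Tu(K,Y)$ consists of a number $N$ in binary and a circuit computing an equivariant labelling $\lambda:\ecken(K_N)\to\ecken(Y)$. (The circuit labels the first vertex of each orbit.) A solution is a \emph{bad simplex} of $K_N$, one whose labels do not span a simplex of $Y$.
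\end{defn}

The complexes $K$ and $Y$ are fixed and not part of the input. If there is no $G$-map $K\to Y$, the problem lies in TFNP. A labelling of any other invariant subdivision can be pulled back to some $K_N$ by simplicial approximation, so the underlying lemma does not depend on our choice of subdivision.

\begin{exam}\label{ex:Q}
Let $V$ be a real representation of $G$. As in \cite{dLZ}, $(K,V)$ is a \emph{Borsuk-Ulam pair} if every $G$-map $K\to V$ has a zero. Let $Q\subset V$ be an invariant polytope with $0$ in its interior, and let $Y_Q$ be the complex of those subsets of $\ecken(Q)$ whose convex hull misses $0$. Then $\Tu(K,Y_Q)$ is the search problem of the Tucker triples $(K_N,V,Q)$ of \cite{dLZ}.

The complex $Y_Q$ maps equivariantly to $V\setminus\{0\}$. It is the nerve of the cover of the unit sphere $S(V)$ by the open hemispheres centred at the directions of the vertices of $Q$. Hence it is homotopy equivalent to $S(V)$ and receives a $G$-map from $S(V)$.
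\end{exam}

We fix some conventions. A $G$-map that is a weak equivalence of the underlying spaces induces a bijection on homotopy classes of $G$-maps out of any free $G$-CW-complex. So we may replace targets by equivalent ones, for example $Y$ by $Y\times EG$. We write $H^*_G$ for Borel cohomology with coefficients in a $G$-module. Postnikov and Moore-Postnikov towers of simply connected $G$-spaces are used in their twisted form \cite{Rob}. Each stage is the homotopy fibre of a $G$-map from the previous stage to $K(J,j+1)$, for a $G$-module $J$. The obstruction to lifting a $G$-map through it, relative to a subcomplex $X'\subset X$, is a natural class in $H^{j+1}_G(X,X';J)$.

For simply connected $Y$, let $Y[1/k]$ be the localization with homotopy groups $\pi_j(Y)\otimes\Z[1/k]$ \cite{BK}. We take it to arise from $Y$ by attaching free orbits of cells of dimension at least two.

\begin{defn}
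A $G$-space $P$ is \emph{$p$-finite} if it is simply connected and $\bigoplus_j\pi_j(P)$ is a finite $p$-group. The pair $(K,Y)$ is \emph{obstructed at $p$} if some $p$-finite $G$-space receives a $G$-map from $Y\times EG$, but none from $K$.
\end{defn}

If $p\nmid|G|$, then $H^{j+1}(G;\pi_jP)=0$ for all $j\ge2$. So $EG$, and hence $K$, maps to $P$. Thus only divisors of $|G|$ can be obstructed.

\begin{defn}
The pair $(K,Y)$ is \emph{tame} if $Y$ is simply connected and the Hurewicz map $\pi_j(Y)\otimes\Q\to H_j(Y;\Q)$ is injective for $2\le j<\dim K$.
\end{defn}

This holds for every $K$ if $Y\simeq\mathbb S^m$ with $m\ge3$ odd. By the rational Hurewicz theorem it also holds if $Y$ is $(m-1)$-connected, $m\ge2$, and $\dim K\le2m-1$.

\begin{thm}\label{thm:main}
Let $(K,Y)$ be tame, and suppose that there is no $G$-map $K\to Y$. Then the set $S$ of obstructed primes is a non-empty set of divisors of $|G|$, and $\Tu(K,Y)$ is complete for the class $\bigcap_{p\in S}\PPA p$.
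\end{thm}

It follows at once from the next three statements. Only the last of them needs tameness.

\begin{thm}\label{thm:member}
If $(K,Y)$ is obstructed at $p$, then $\Tu(K,Y)$ lies in $\PPA p$.
\end{thm}

\begin{thm}\label{thm:hard}
Let $Y$ be simply connected and $k\ge2$. If there is a $G$-map $K\to Y[1/k]$, then every problem in $\bigcap_{p\mid k}\PPA p$ reduces to $\Tu(K,Y)$.
\end{thm}

\begin{thm}\label{thm:local}
Let $(K,Y)$ be tame, and let $k$ be the product of the obstructed primes. Then there is a $G$-map $K\to Y[1/k]$.
\end{thm}

Indeed, if $S$ were empty, Theorem~\ref{thm:local} would give a $G$-map $K\to Y$.

\section{The counting ring of a search problem}\label{sec:ring}

The construction below adapts the Grothendieck ring of definable sets of Kraj\'\i\v cek and Scanlon \cite{KS}. It is also related to the connection between parity arguments and Nullstellensatz proofs \cite{BCEIP}.

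Fix a problem $\Pi$ in TFNP. A \emph{family} $U$ assigns to each instance $I$ a set $U_I$ of strings of polynomial length, with membership decidable in polynomial time. A \emph{map} of families consists of maps $U_I\to U'_I$ that are computable in polynomial time, given $I$. An \emph{isomorphism} is a map with an inverse map. Families have disjoint unions and fibre products. A finite set is regarded as a constant family, and $pA$ denotes the union of $p$ copies of $A$. A family $W$ is \emph{null} if from $I$ and any $w\in W_I$ a solution of $I$ can be computed in polynomial time.

\begin{defn}
For a family $U$, let $\cR(U)$ be the abelian group generated by the isomorphism classes $[A]$ of maps $A\to U$, subject to $[A\sqcup B]=[A]+[B]$, and to $[W]=0$ for null $W$. The fibre product over $U$ makes it a commutative ring. The \emph{counting ring} of $\Pi$ is $\cR=\cR(\pt)$.
\end{defn}

A map $f:U\to U'$ induces a ring homomorphism $f^*:\cR(U')\to\cR(U)$ by pull-back. It also induces an $\cR$-linear map $f_*:\cR(U)\to\cR(U')$ by composition, which should be read as summation over the fibres. In a pull-back square the two operations commute. Moreover $\cR(U\sqcup U')=\cR(U)\times\cR(U')$, and $\cR(W)=0$ if $W$ is null.

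\begin{lem}\label{lem:inv}
The problem $\Pi$ lies in $\PPA p$ if and only if $p$ is invertible in $\cR$.
\end{lem}

\begin{proof}
Suppose that $\Pi$ reduces to Partition modulo $p$, and let $U_I=\{0,\dots,n_I-1\}$ be the ground set produced from $I$. The elements on cycles of length $p$ form a family isomorphic to $pA$, where $A$ consists of the least elements of these cycles. The other elements form a null family. So $[U]\in p\cR$. Choose $0<r_I<p$ with $r_In_I\equiv1 \pmod p$. Division with remainder gives $U\times\{1,\dots,r\}\cong\pt\sqcup pB$ for a family $B$. Hence $1\in p\cR$.

Conversely, let $1=p([B]-[A])$. Then there are a family $C$, null families $W,W'$ and an isomorphism
\[
\varphi:\ U=\pt\sqcup pA\sqcup C\sqcup W\ \longrightarrow\ U'=pB\sqcup C\sqcup W'.
\]
Encode $U_I$ and $U'_I$ as subsets of disjoint intervals of integers, and take $p$ copies of both intervals. We form blocks of size $p$ as follows.
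\begin{itemize}
\item The copies of a number outside $U_I\cup U_I'$ form a block.
\item For $x\in U_I$, the first $p-1$ copies of $x$ and the first copy of $\varphi(x)$ form a block.
\item One copy of $U$ and $p-1$ copies of $U'$ remain. In them, $pA$ and the copies of $pB$ split into blocks, and so do the $p$ copies of $C$.
\end{itemize}
Delete the remaining copy of $\pt$. The ground set now has a known size, congruent to $-1$ modulo $p$. Permute each block cyclically and fix all other elements. Every solution of this instance of Partition modulo $p$ lies in a copy of $W$ or $W'$, and so yields a solution of $I$.
\end{proof}

\begin{lem}\label{lem:frob}
Every element of $\cR(U)/p$ satisfies $x^p=x$.
\end{lem}

\begin{proof}
The $p$-th power map is additive modulo $p$, so let $x=[A]$. The group $\Z_p$ rotates the $p$-fold fibre power of $A$ over $U$. The fixed part is $A$. The rest is isomorphic over $U$ to $pA'$, where $A'$ consists of the lexicographically least elements of the free orbits.
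\end{proof}

\section{From obstructions to counting arguments}\label{sec:member}

We will show that if no counting argument modulo $p$ finds a bad simplex, then there is something very close to a map $K\to Y$. The nearest topological relative of this step is Podkorytov's theorem that homotopy invariants of maps into spaces with finite $p$-groups as homotopy groups have finite degree \cite{Pod}. The passage to finite quotients comes from $p$-profinite homotopy theory \cite{Mor}. We do not need the results of either paper.

\begin{prop}\label{prop:corr}
Suppose that $\Pi=\Tu(K,Y)$ lies in TFNP but not in $\PPA p$. Then there is a directed inverse system of $G$-CW-complexes $T_\alpha$, with compatible $G$-maps $K\leftarrow T_\alpha\to Y$, such that
\[
H^*(K;\F_p)\longrightarrow\colim_\alpha H^*(T_\alpha;\F_p)
\]
is an isomorphism.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:inv} the ring $\cR/p$ is non-zero, and by Lemma~\ref{lem:frob} each of its residue fields is $\F_p$. Choose a homomorphism $\cR\to\F_p$ and put $\cB(U)=\cR(U)\otimes_\cR\F_p$. The operations $f^*$ and $f_*$ descend to these rings, and all their elements satisfy $x^p=x$. For a finite set $X$, the ring $\cB(X)$ is the function ring $\F_p^X$.

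\emph{Step 1: a cosimplicial ring.} Let $L_m$ be the family of weakly increasing sequences $(x^0,\dots,x^m)$ that span a simplex of $K_N$. Let $K_m$ be the set of weakly increasing sequences that span a simplex of $K$. Let $Y_m$ be the set of all sequences $(y_0,\dots,y_m)$ that span a simplex of $Y$. Omitting and repeating entries makes these simplicial objects with $G$-action. So $\cB(L_\bullet)$ is a cosimplicial ring, and in particular a cochain complex.

Send a vertex of $K_N$ to the largest vertex of its carrier in $K$. In coordinates this is $x\mapsto v_j$ with $j=\#\{i:x_i>0\}$, which is monotone. We obtain a map $\pi:L_\bullet\to K_\bullet$. The bad sequences form a null subfamily of $L_m$, so deleting them does not change $\cB(L_m)$, and $\lambda$ maps the remaining ones to $Y_m$. Thus we have equivariant homomorphisms of cosimplicial rings
\begin{equation}\label{eq:span}
\F_p^{K_\bullet}\ \xrightarrow{\ \pi^*\ }\ \cB(L_\bullet)\ \xleftarrow{\ \lambda^*\ }\ \F_p^{Y_\bullet}.
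\end{equation}

\emph{Step 2: $\pi^*$ is an isomorphism in cohomology.} The action plays no role here, and we prove the claim for all subcomplexes $K'\subset K$, with their subfamilies $L_\bullet(K')$. Since $\cB$ turns disjoint unions into products, both sides have Mayer-Vietoris sequences, and $\pi^*$ respects them. By induction on the number of simplices and the five lemma, it suffices to treat a single simplex $\sigma$.

For $0\le t\le N$ put $h_t(x)=(\min(x_i,t))_i$. For $0\le t<N$ and $0\le i\le m$ put
\[
\rho_i(t,x^0,\dots,x^m)=(h_tx^0,\dots,h_tx^i,h_{t+1}x^i,\dots,h_{t+1}x^m).
\]
This sequence is weakly increasing. Its ends differ by at most one in each coordinate, because $b\le a+1$ implies $\min(b,t+1)\le\min(a,t)+1$. So $\rho_i$ is a map of families $\{0,\dots,N-1\}\times L_m(\sigma)\to L_{m+1}(\sigma)$.

Let $\mathrm{pr}$ be the projection of this product to $L_m(\sigma)$, and put $D=\sum_i(-1)^i\,\mathrm{pr}_*\rho_i^*$. The operation $\mathrm{pr}_*$ commutes with pull-back along face maps. The usual prism identities therefore give
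\[
\delta D+D\delta=\mathrm{pr}_*H_1^*-\mathrm{pr}_*H_0^*,\qquad\text{where } H_\varepsilon(t,x)=h_{t+\varepsilon}(x).
\]
The shift $t\mapsto t+1$ is an isomorphism of families. It cancels the part $t<N-1$ of the first term against the part $t>0$ of the second. What remains is $h_N^*-h_0^*$. As $h_N$ is the identity and $h_0$ is constant, $\cB(L_\bullet(\sigma))$ has the cohomology of a point, generated by $1$. The claim follows.

\emph{Step 3: finite subrings.} The two outer rings in \eqref{eq:span} are generated, as cosimplicial rings, by their finite parts of degree zero. Let $\cB_\alpha^\bullet$ run through the finitely generated $G$-invariant cosimplicial subrings of $\cB(L_\bullet)$ that contain the images of $\pi^*$ and $\lambda^*$. They form a directed system with union $\cB(L_\bullet)$.

Each $\cB_\alpha^m$ is a finitely generated $\F_p$-algebra satisfying $x^p=x$. It is therefore the ring of functions on the finite set $\Hom(\cB^m_\alpha,\F_p)$ of ring homomorphisms. These sets form a simplicial $G$-set with cochain complex $\cB_\alpha^\bullet$. Let $T_\alpha$ be its realization. By \eqref{eq:span} it maps to $|K_\bullet|=K$ and to $|Y_\bullet|$, which in turn maps affinely to $Y$. The colimit of the cochain complexes is $\cB(L_\bullet)$, so Step 2 finishes the proof.
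\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:member}]
Let $P$ be a $p$-finite $G$-space that receives a $G$-map from $Y\times EG$ but none from $K$. Then there is no $G$-map $K\to Y$, so the problem lies in TFNP. Suppose that it is not in $\PPA p$, and take the system of Proposition~\ref{prop:corr}.

The $T_\alpha$ are free, since they map to $K$. Fix an index $\alpha_0$ and a $G$-map $T_{\alpha_0}\to Y\times EG\to P$. It induces compatible maps $T_\alpha\to P$ for all $\alpha\ge\alpha_0$. Let $C_\alpha$ be the mapping cylinder of $T_\alpha\to K$. Then $\colim_\alpha H^*(C_\alpha,T_\alpha;\F_p)=0$. By induction on the order, the same holds with coefficients in any finite abelian $p$-group $J$. If $J$ is a $G$-module, the spectral sequence with terms $H^s(G;H^t(C_\alpha,T_\alpha;J))$ gives
\begin{equation}\label{eq:van}
\colim_\alpha H^*_G(C_\alpha,T_\alpha;J)=0.
\end{equation}

Now climb the Postnikov tower of $P$. Its first stage $P_1$ is contractible, so $T_{\alpha_0}\to P_1$ extends over $C_{\alpha_0}$. Suppose that $T_\alpha\to P_{j-1}$ has been extended over $C_\alpha$. The obstruction to lifting the extension to $P_j$, relative to $T_\alpha$, lies in $H^{j+1}_G(C_\alpha,T_\alpha;\pi_jP)$. By \eqref{eq:van} it vanishes after passing to a larger index. The tower is finite, so we arrive at a $G$-map $C_\alpha\to P$. Its restriction to $K$ contradicts the choice of $P$.
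\end{proof}

\section{From counting arguments to labellings}\label{sec:hard}

Let $\Pi$ again be any problem in TFNP. We do homotopy theory with maps whose discontinuities give away solutions. Points of a finite complex are written in barycentric coordinates, and $|\cdot|$ is the $\ell_1$-norm. All piecewise linear (PL) maps are defined over $\Q$.

\begin{defn}
A \emph{$\Pi$-map} $f:X\pto X'$ of finite complexes assigns to each instance $I$ a function $f_I$ from the rational points of $X$ to those of $X'$, with two properties.
\begin{enumerate}
\item $f_I(x)$ is computable in polynomial time from $I$ and $x$.
\item For some polynomial $q$, a solution of $I$ is computable in polynomial time from $I$ and any \emph{violating pair}, meaning points $x,x'$ with
\[
|f_I(x)-f_I(x')|>2^{q(|I|)}|x-x'|.
\]
\end{enumerate}
\end{defn}

PL maps are $\Pi$-maps, and $\Pi$-maps can be composed. They can also be glued, because (2) need only be checked for pairs in a common simplex. To see this, note that points with disjoint supports have the maximal distance $2$ and never violate. Otherwise let $x''$ be the coordinatewise minimum of $x$ and $x'$, rescaled to have sum one. It shares a simplex with each of them, and lies within $|x-x'|$ of each. So if $x,x'$ violate the bound for $q+1$, then $x,x''$ or $x'',x'$ violate it for $q$.

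\begin{lem}\label{lem:red}
If there is an equivariant $\Pi$-map $f:K\pto Y$, then $\Pi$ reduces to $\Tu(K,Y)$.
\end{lem}

\begin{proof}
Let $v=|\ecken(Y)|$ and take $N>2^{q(|I|)}v(\dim K+1)$. Label each vertex $x$ of $K_N$, equivariantly, by a vertex of $Y$ at which $f_I(x)$ has coordinate at least $1/v$. Suppose that a simplex $\{x^0,\dots,x^m\}$ contains no violating pair. Its diameter is at most $(\dim K+1)/N$, so $|f_I(x^i)-f_I(x^0)|<1/v$ for all $i$. Hence all its labels lie in the support of $f_I(x^0)$, and the simplex is not bad.
\end{proof}

Let $Z$ be the simplicial $G$-set whose $j$-simplices are the $\Pi$-maps $\Delta^j\pto Y$. It is a Kan complex, by gluing and because a simplex has a PL retraction onto each horn. For a complex $X$ with ordered simplices, the simplicial maps $X\to Z$ are exactly the $\Pi$-maps $X\pto Y$.

The elementary theory of the singular complex uses only gluing and composition with PL maps. So the homotopy groups of $Z$ at a vertex $y$ of $Y$ have the usual description. The group $\pi_j(Z,y)$ consists of the $\Pi$-maps $[0,1]^j\pto Y$ that are constantly $y$ on the boundary, modulo $\Pi$-homotopy relative to the boundary. The sum is concatenation in any one coordinate.

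\begin{prop}\label{prop:div}
If $k$ is invertible in the counting ring $\cR$, then multiplication by $k$ is bijective on $\pi_j(Z,y)$ for all $j\ge2$.
\end{prop}

\begin{proof}
Let $A$ be a family, encoded as a subset of $\{0,\dots,n-1\}$, where $n=n_I$ has polynomially many digits. Let $f$ represent an element of $\pi_j(Z,y)$. Define $A\cdot f$ by placing a rescaled copy of $f$ on the slab $[\frac an,\frac{a+1}n]\times[0,1]^{j-1}$ for each $a\in A_I$, and the constant $y$ elsewhere.

We will also move such boxes around. As long as their interiors stay disjoint, their sides are at least $2^{-\mathrm{poly}(|I|)}$, their speed is bounded, and the box containing a given point can be computed, the result is a $\Pi$-map. Indeed, its difference from $y$ is the sum over the boxes of the terms $f(\xi_a)-y$. Here $\xi_a$ is the position relative to box $a$, projected to the nearest point of $[0,1]^j$. At most two terms matter for a given pair of points. So, for a large enough polynomial, a violating pair yields a violating pair for $f$.

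Applying the construction to homotopies shows that $[f]\mapsto[A\cdot f]$ is well defined. It is an endomorphism, since it commutes with concatenation in the second coordinate.

Let $\varphi:A\to B$ be an isomorphism, with $B$ encoded in $\{0,\dots,n'-1\}$. We deform $A\cdot f$ into $B\cdot f$ in three phases. First shrink the slab of $a$, in the second coordinate, to the row $[\frac{\varphi(a)}{n'},\frac{\varphi(a)+1}{n'}]$. Next slide and rescale the box within this row until it occupies the column of $\varphi(a)$. Finally expand it to the full slab. In each phase, every column or every row contains at most one box, and that box is found by evaluating $\varphi$ or $\varphi^{-1}$. So the endomorphism depends only on the isomorphism class of $A$, and not on the encoding.

Concatenation in the first coordinate shows that $A\sqcup B$ acts as the sum of $A$ and $B$. The family $\pt$ acts as the identity. A null family $W$ acts as zero: take the homotopy that equals $W\cdot f$ at time $0$ and is constantly $y$ afterwards. A violating pair contains a point in the slab of some $w\in W_I$, and $w$ yields a solution.

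We have obtained an additive map $\cR\to\operatorname{End}\pi_j(Z,y)$ sending $1$ to the identity. The image of $k^{-1}$ is inverse to multiplication by $k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Let $\Pi$ lie in $\PPA p$ for all primes $p\mid k$. By Lemma~\ref{lem:inv}, $k$ is invertible in $\cR$. The identity of $Y$, viewed as a $\Pi$-map on the barycentric subdivision, gives a $G$-map $Y\to|Z|$.

We extend it over $Y[1/k]$. The $2$-cells cause no difficulty, as $Y$ is simply connected. The further obstructions lie in $H^{j+1}_G(Y[1/k],Y;\pi_j(Z,y))$ for $j\ge2$. These groups vanish: the coefficients are $\Z[1/k]$-modules by Proposition~\ref{prop:div}, and the pair is $\Z[1/k]$-acyclic.

Hence there is a $G$-map $K\to|Z|$. Since $K$ is free and $Z$ is Kan, there is also a simplicial $G$-map $K\to Z$. This is an equivariant $\Pi$-map $K\pto Y$, and Lemma~\ref{lem:red} applies.
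\end{proof}

\section{Local vs.\ global obstructions}\label{sec:local}

The next proof is an argument in the style of Sullivan's arithmetic square. Conditions like tameness also govern the decidability of extension problems \cite{Man}. We use one classical consequence of the computation of the cohomology of Eilenberg-MacLane spaces \cite{Car}. For $p\nmid k$, and $n$ running through the integers prime to $k$, ordered by divisibility,
\begin{equation}\label{eq:good}
\colim_n H^*(K(\Z/n,j);\F_p)\ \cong\ H^*(K(\Z[1/k],j);\F_p).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Put $\Lambda=\Z[1/k]$ and $d=\dim K$. Let $Y'$ be the Postnikov section of $Y[1/k]$ that keeps the homotopy groups in degrees below $d$. It suffices to find a $G$-map $K\to Y'$. All integers $n,n'$ below are prime to $k$, and all fibre products are homotopy pull-backs.

\emph{Step 1: the linear part.} For $2\le j<d$ let $M_j=(\pi_j(Y)/\text{torsion})\otimes\Lambda$. By tameness and Maschke's theorem, the rational Hurewicz map has a $G$-linear left inverse. This is an element of
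\[
\Hom_G(H_j(Y;\Q),M_j\otimes\Q)=H^j_G(Y;M_j)\otimes\Q .
\]
A non-zero multiple of it comes from $H^j_G(Y;M_j)=H^j_G(Y';M_j)$. Together these classes define a $G$-map $Y'\to E=\prod_jK(M_j,j)$, which is an isomorphism on rational homotopy groups. Its homotopy fibre is connected and has finitely many non-zero homotopy groups. Each is a finitely generated torsion $\Lambda$-module, hence finite of order prime to $k$.

\emph{Step 2: the finite part.} Put $E_n=\prod_jK(M_j/nM_j,j)$. Call a $G$-space \emph{small} if it is connected and has finitely many non-zero homotopy groups, all finite of order prime to $k$. We claim that
\[
Y'\simeq E\times_{E_n}P
\]
for some $n$ and some small $G$-space $P$ over $E_n$.

We prove this for each stage $X$ of the finite Moore-Postnikov tower of $Y'\to E$, beginning with $X=E$, $n=1$ and $P=\pt$. Suppose that $X\simeq E\times_{E_n}P$. For multiples $n'$ of $n$ put $P^{n'}=E_{n'}\times_{E_n}P$. This space is small, and $X\simeq E\times_{E_{n'}}P^{n'}$. The fibres of $X\to P$ and of $P^{n'}\to P$ are
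\[
\prod\nolimits_jK(nM_j,j)\qquad\text{and}\qquad\prod\nolimits_jK(nM_j/n'M_j,j).
\]
Let $J$ be a finite $G$-module of order prime to $k$. By \eqref{eq:good} and the K\"unneth formula, the $J$-cohomology of the first fibre is the colimit of that of the second. Compare the Serre spectral sequences over the Borel construction of $P$, which has a model with finite skeleta. This gives
\[
\colim_{n'}H^*_G(P^{n'};J)\cong H^*_G(X;J).
\]
So the class that defines the next stage of the tower comes from some $P^{n'}$. Its homotopy fibre over $P^{n'}$ is the new space $P$, and the claim follows.

\emph{Step 3: assembling a map.} Take $n$ and $P$ as in the claim. Let $c$ be the exponent of the torsion subgroup of the finitely generated $\Lambda$-module $\bigoplus_jH^{j+1}_G(K;M_j)$. It is prime to $k$.

The space $P^{cn}$ is small. It is simply connected, since $Y'\to P^{cn}$ has a connected fibre. It is therefore equivalent to a finite product of $p$-finite $G$-spaces with $p\nmid k$, namely its localizations. Each factor receives a $G$-map from $Y\times EG$, and none of these primes is obstructed. So $K$ maps to each factor, and hence to $P^{cn}$.

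We now have a $G$-map $K\to P$ whose composite with $P\to E_n$ factors through $E_{cn}$. The map to $E_{cn}$ is given by classes $x_j\in H^j_G(K;M_j/cnM_j)$. The obstructions to lifting $K\to E_n$ to $E$ are the Bocksteins
\[
\beta_n(x_j\bmod n)=c\,\beta_{cn}(x_j)\in H^{j+1}_G(K;M_j).
\]
They vanish, since $\beta_{cn}(x_j)$ is a torsion class. Thus $K$ maps to $E\times_{E_n}P\simeq Y'$.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\section{Borsuk-Ulam pairs and constructive proofs}\label{sec:appl}

Example~\ref{ex:Q} turns Theorem~\ref{thm:main} into a statement about Tucker triples.

\begin{cor}\label{cor:pairs}
Let $(K,V)$ be a Borsuk-Ulam pair, with $K$ free and $\dim V\ge3$. Suppose that $\dim V$ is even or that $\dim K\le2\dim V-3$. Then $\Tu(K,Y_Q)$ is complete for $\bigcap_{p\in S}\PPA p$, where $S$ is a non-empty set of prime divisors of $|G|$ that does not depend on the polytope $Q$. If $G$ is a $p$-group, the problem is $\PPA p$-complete.
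\end{cor}

\begin{exam}
Let $G=(\Z_p)^r$, let $W_G$ be the regular representation modulo the trivial one, and let $N=n(p^r-1)\ge3$. The $(N+1)$-fold join of $G$ and the representation $(W_G)^n$ form a Borsuk-Ulam pair, by the theorem of \"Ozaydin, Sarkaria and Volovikov (see \cite[Theorem~1]{dLZ}). Both have dimension $N$. So, for each such $n$, the Tucker-property of $G$ from \cite{dLZ} is $\PPA p$-complete. The case $r=1$ is contained in the work of \cite{FHSZ}.
\end{exam}

\begin{exam}
Let $G=\Z_2\times\Z_2$ act on $\mathbb S^n\times\mathbb S^n$ by the two antipodal maps, and let both generators act on $V$ by $-1$. Equivariant maps are then called biskew.

A biskew map $\mathbb S^{15}\times\mathbb S^{15}\to\mathbb S^{15}$ has odd degree in both variables. Its Hopf construction would have odd Hopf invariant, which is impossible by Adams' theorem \cite{Ada}. So $(\mathbb S^{15}\times\mathbb S^{15},\mathbb R^{16})$ is a Borsuk-Ulam pair, although its Euler class modulo two, $(a+b)^{16}\in\F_2[a,b]/(a^{16},b^{16})$, is zero. By Corollary~\ref{cor:pairs} its Tucker problem is PPA-complete.

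Similarly, if $\mathbb RP^n$ does not immerse in $\mathbb R^m$, where $m>n$, then there is no biskew map $\mathbb S^n\times\mathbb S^n\to\mathbb S^m$ \cite{AGJ}. Since $2n\le2m-1$, every such non-immersion theorem gives a PPA-complete Tucker problem, whichever cohomology theory was used to prove it.
\end{exam}

Theorems~\ref{thm:member} and~\ref{thm:hard} also settle the complexity of Dold's theorem \cite{Dold}, without any tameness.

\begin{cor}
Let $G$ be non-trivial. If $Y$ is simply connected, then $\Tu(K,Y)$ is hard for $\bigcap_{p\mid\,|G|}\PPA p$. If $K$ is $n$-connected, $n\ge2$, and $Y$ is free of dimension at most $n$, then $\Tu(K,Y)$ lies in this class.
\end{cor}

\begin{proof}
The groups $H^{j+1}(G;\pi_j(Y)[1/|G|])$ vanish. So $EG$, and hence $K$, maps to $Y[1/|G|]$, and Theorem~\ref{thm:hard} gives the first statement.

For the second, let $C\subset G$ have prime order $p$, and put $J=\F_p[G/C]$. By Shapiro's lemma there is a non-zero class in $H^{n+1}(G;J)$. The homotopy fibre $P$ of the corresponding $G$-map $EG\to K(J,n+1)$ is $p$-finite. The class vanishes on $Y$ for reasons of dimension. It does not vanish on $K$, as $K$ is $n$-connected. So $(K,Y)$ is obstructed at $p$, and Theorem~\ref{thm:member} applies.
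\end{proof}

The dimension condition in Corollary~\ref{cor:pairs} first fails for $\dim V=3$ and $\dim K=4$. There the local-global principle fails too. The example encodes a quadratic equation, as in \cite{CKMVW}.

\begin{exam}\label{ex:wild}
Let $G=\Z_2$. To the antipodal $2$-sphere attach two further $2$-spheres, at two antipodal points. Let $\eta_0$ and $\eta_1$ be the Hopf maps of the central sphere and of one outer sphere. Form $K$ by attaching a $4$-cell along $7\eta_0+\eta_1$, together with its mirror image.

An equivariant map from the $2$-skeleton to $\mathbb S^2$ has odd degree $a$ on the central sphere and some degree $b$ on the outer one. It sends the attaching map to $7a^2+b^2\neq0$ in $\pi_3(\mathbb S^2)=\Z$. So $(K,\mathbb R^3)$ is a Borsuk-Ulam pair. However, $-7$ is a square in the $2$-adic integers. Given a $G$-map from $\mathbb S^2$ to a $2$-finite space $P$, take $a=1$ and choose $b$ so that $|\pi_3P|$ divides $7+b^2$. The composite map to $P$ then extends over $K$. Hence no prime is obstructed.
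\end{exam}

\section{Targets with a fundamental group}\label{sec:universal}

\begin{thm}\label{thm:universal}
For every problem $\Pi$ in TFNP there is a finite connected free $\Z_2$-complex $Y$ such that there is no $\Z_2$-map $\mathbb S^2\to Y$ from the antipodal sphere, and $\Pi$ reduces to $\Tu(\mathbb S^2,Y)$.
\end{thm}

Thus the only class closed under reductions that contains all total Tucker problems is TFNP itself. The group in the proof is a variant of the one used by Aanderaa and Cohen \cite{AC} for the word problem. A link between word problems and propositional proofs was studied by Kraj\'\i\v cek \cite{Kra}. For Britton's lemma, and for the fact that HNN-extensions and amalgams of torsion-free groups are torsion-free, see \cite{LS}.

\begin{proof}
\emph{Step 1: a machine.} Take a deterministic one-tape Turing machine with alphabet $\{0,\dots,m-1\}$, blank $0$ and positive integers as states, which works as follows. Started in state $1$, it reads the longest word in the letters $1,2$ that begins at the head, and regards it as an instance $I$. It clears and marks a workspace of polynomial size, so that the rest of the tape has no influence. It then tests all candidate solutions in order, and halts in state $3$ when it finds a solution. If the last candidate fails, it erases the workspace and halts in state $2$. As $\Pi$ is total, it never gets from state $1$ to state $2$.

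Write a configuration as a point of $\Z^3$: the state, followed by the left and right halves of the tape in base $m$. The scanned letter is the lowest digit of the right half. The moves to the right and to the left are described by finitely many rules of the form
\begin{align*}
(q,\,u_1,\,mu_2+b)&\sim(q',\,mu_1+b',\,u_2),\\
(q,\,mu_1+a,\,mu_2+b)&\sim(q',\,u_1,\,m^2u_2+mb'+a),
\end{align*}
with letters $a,b,b'$ and arbitrary $u_1,u_2\in\Z$. Add the rules $(0,0,u)\sim(0,0,mu+b)$ for $b=1,2$, and $(0,0,u)\sim(1,0,u)$. These allow us to write down an instance and start the machine. The $i$-th rule has the shape $a_i+M_iu\sim a_i'+M_i'u$, with injective linear maps $M_i,M_i':\Z^{d_i}\to\Z^3$.

Let $e=(2,0,0)$, and let $C$ be the set of configurations of the machine from which it reaches $e$. If $z\sim z'$, then $z\in C$ if and only if $z'\in C$. For the moves this holds because the machine is deterministic, and one side of a move is non-negative exactly when the other is. For the added rules, neither side is ever in $C$. In particular $0\notin C$.

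For each $I$ there is a sequence $0=z_0,z_1,\dots,z_T=e$, with $T\le2^{\mathrm{poly}(|I|)}$ and $z_\nu$ computable from $I$ and $\nu$ in polynomial time, with the following property. For each $\nu<T$, either $z_\nu=z_{\nu+1}$, or $z_\nu\sim z_{\nu+1}$, or $\nu$ yields a solution of $I$. To get it, write down $I$ and run the set-up phase. Then allot a fixed polynomial number of indices to each candidate, and list the run of its test, starting from the configuration in which that test would begin. Repeat entries as needed. The sequence can only break at the end of a successful test.

\emph{Step 2: a group.} Let $F=\Z^3*\langle t\rangle$ and $t_z=ztz^{-1}$. The $t_z$ freely generate the normal closure of $t$. Define homomorphisms $\varphi_i,\psi_i:\Z^{d_i}*\langle t\rangle\to F$ by $M_i$ and $M_i'$ on the first factor, and by $t\mapsto t_{a_i}$ and $t\mapsto t_{a_i'}$, respectively. They send the $t_u$ to distinct basis elements, so they are injective. Let $H$ be the HNN-extension of $F$ with stable letters $r_i$ conjugating $\varphi_i$ into $\psi_i$.

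Put $F_C=\langle t_z:z\in C\rangle$. By Step 1,
\[
\varphi_i^{-1}(F_C)=\langle t_u:a_i+M_iu\in C\rangle=\psi_i^{-1}(F_C).
\]
Hence removing a pinch from a word in $F_C$ and the $r_i$ gives a word of the same kind. By Britton's lemma, the subgroup generated by $F_C$ and the $r_i$ meets $F$ in $F_C$. So $t=t_0$ does not lie in the subgroup generated by $t_e$ and the $r_i$.

Let $\Gamma_0$ arise from $H$ by adding a letter $h$ that commutes with $t_e$ and all $r_i$. This is another HNN-extension. It is finitely presented and torsion-free, and $w=[h,t]\ne1$ by Britton's lemma. The amalgam $\Gamma=\langle\Gamma_0,c\mid c^2=w\rangle$ is torsion-free as well.

\emph{Step 3: the complex.} Let $\mathbb T^3=\mathbb R^3/\Z^3$. For $z\in\Z^3$ let $\ell_z$ be the loop in $\mathbb T^3\vee\mathbb S^1$ that follows the segment from $0$ to $z$, runs once around $\mathbb S^1$, and returns. It represents $t_z$. Realize $\varphi_i$ on $\mathbb T^{d_i}\vee\mathbb S^1$ by the linear map $M_i$ and the loop $\ell_{a_i}$, and realize $\psi_i$ in the same way.

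Build $X_0$ from $\mathbb T^3\vee\mathbb S^1$ by attaching the cylinders $(\mathbb T^{d_i}\vee\mathbb S^1)\times[0,1]$ along $\varphi_i$ and $\psi_i$, a loop $h$, and squares along $[h,r_i]$ and $[h,\ell_e]$. Build $X$ by attaching a loop $c$ and a disc along $c^2w^{-1}$. Then $\pi_1X_0=\Gamma_0$ and $\pi_1X=\Gamma$. Triangulate this pair up to homotopy. By relative simplicial approximation, the finitely many pieces just listed may be taken to map into it by compatible PL maps.

Let $Y$ be the double cover of $X$ given by $c\mapsto1$ and $\Gamma_0\mapsto0$ in $\Z_2$. A $\Z_2$-map $\mathbb S^2\to Y$ would induce a map $\mathbb RP^2\to X$ that is non-trivial on fundamental groups. Since $\Gamma$ is torsion-free, there is none.

\emph{Step 4: the reduction.} Let $w_z$ be the loop $[h,\ell_z]$. Suppose that $z\sim z'$ by rule $i$ with parameter $u$. The $i$-th cylinder gives a homotopy from $\varphi_i\circ\ell_u$ to $\psi_i\circ\ell_u$, during which the base point runs along $r_i$. Straightening broken segments in $\mathbb R^3$ deforms these two loops into $\ell_z$ and $\ell_{z'}$. Together with the square $[h,r_i]$ we obtain a free homotopy from $w_z$ to $w_{z'}$. It can be evaluated in polynomial time and has Lipschitz constant $O(1+|z|+|z'|)$.

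Divide a PL disc into $T$ concentric annuli of equal width and a central disc of fixed size. On the $\nu$-th annulus use this homotopy if $z_\nu\sim z_{\nu+1}$, and the stationary homotopy of $w_{z_\nu}$ otherwise. Fill the centre with the square $[h,\ell_e]$. For a large enough polynomial $q$, a violating pair must lie next to an annulus at which the sequence breaks, and so it yields a solution. We have constructed a $\Pi$-map from the disc to $X_0$ with the fixed boundary loop $w_0$.

The subcomplex $X_0$ lifts to $Y$. The loop $c^2$ lifts to an equivariant map $\mathbb S^1\to Y$, which is homotopic to a lift of $w_0$ and therefore extends to a $\Pi$-map of the upper hemisphere. Extend it to the lower hemisphere by symmetry and apply Lemma~\ref{lem:red}.
\end{proof}

\section{Towards constructive proofs beyond the tame range}

For tame pairs, the proof of a Borsuk-Ulam-theorem leaves a single trace in the search problem: the set of obstructed primes. Three questions remain open.

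First, our reductions are polynomial for each fixed pair $(K,Y)$, and the proof of Theorem~\ref{thm:member} shows that a reduction exists without writing it down. Applications in which the dimension is part of the input would require bounds on how the reduction grows along the Postnikov tower. Second, we have assumed that the action on $K$ is free. For other actions one would expect Bredon cohomology to take over. Third, we do not know the complexity of Example~\ref{ex:wild}. It is PPA-hard, but its proof rests on the positivity of a square and not on a congruence. This suggests that the pairs outside the tame range define new classes of search problems, indexed by Diophantine equations.

\end{document}
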